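\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Infinite chains of beatings]{Infinite chains of beatings and exponential growth of Sobolev norms in a cubic Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

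\begin{abstract}
This paper is about the defocusing--focusing system
\[
i\partial_tu+\partial_x^2u=\eps^2|v|^2u,\qquad i\partial_tv+\partial_x^2v=-\eps^2|u|^2v,\qquad (t,x)\in\R\times\Sone .
\]
We construct solutions whose mass travels through any prescribed infinite sequence of Fourier modes without immediate returns. We deduce that Sobolev norms can grow exponentially, and that the optimal exponent is $\eps^2\|u\|_{L^2}\|v\|_{L^2}$, in every space $H^s$ with $s>0$ and for all values of the masses. Smooth solutions can exceed any subexponential rate, analytic solutions can converge weakly to zero, and the flow has infinite topological entropy. The solutions are controlled on the whole time axis.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}
Let $\Sone=\R/2\pi\Z$ carry the measure $dx/2\pi$, and let $\eps>0$. We study the solutions $U=(u,v)$ of
\begin{equation}\label{sys}
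\left\{\begin{aligned}
&i\partial_tu+\partial_x^2u=\eps^2|v|^2u,\qquad (t,x)\in\R\times\Sone,\\
&i\partial_tv+\partial_x^2v=-\eps^2|u|^2v .
\end{aligned}\right.
\end{equation}
Written for $(u,\bar v)$, this system describes two waves with opposite dispersions, coupled by cross-phase modulation. It is Hamiltonian, and it preserves the masses $\|u\|_{L^2}^2$, $\|v\|_{L^2}^2$ and the energy
\begin{equation}\label{energy}
\int |\partial_xu|^2-|\partial_xv|^2+\eps^2|u|^2|v|^2 .
\end{equation}
By Bourgain's theory \cite{Bou93}, it is globally well posed in $H^s$ for all $s\geq0$.

Gr\'ebert, Paturel and Thomann \cite{GPT}, following \cite{GV,GT}, studied \eqref{sys} along with the system in which both signs are positive. They found a beating effect, that is, a periodic exchange between two Fourier modes, lasting for a time $\eps^{-3}$. The norms $\|U\|_{H^s}$ of their solutions stay almost constant, so the growth of norms which they deduce concerns a linear equation with a time-dependent potential. Two questions remain. Can such exchanges be followed for all times? Can they make the norms of the nonlinear system itself unbounded?

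The second question, together with that of the speed of growth, is Bourgain's problem \cite{Bou00}. For the defocusing cubic equation on $\mathbb T^2$, large finite growth was obtained in \cite{CKSTT,GK}. Unbounded orbits were then found for truncated nonlinearities \cite{Hani} and on $\R\times\mathbb T^2$ \cite{HPTV}. Recently Chen \cite{Chen1} constructed them on $\mathbb T^2$, with the subpolynomial rate $\log\|u(t)\|_{H^s}\asymp(\log t/\log\log t)^{1/2}$ when $s>2$. Exponential growth is known for non-dispersive models: variants of the Szeg\H o equation \cite{Xu,Thi}, and the half-wave equation for $1/2<s<3/2$ \cite{Chen2}. For Schr\"odinger equations with a power nonlinearity on the circle, there are polynomial upper bounds \cite{Soh}, and we know of no earlier example of an unbounded orbit in a globally well-posed case. Schwinte and Thomann \cite{ST} proved optimal polynomial growth for the analogue of \eqref{sys} in the lowest Landau level. They considered it likely that polynomial bounds also hold for the Schr\"odinger systems, with either sign.

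We answer both questions for \eqref{sys}, and we determine the maximal speed of growth, which turns out to be exponential. The minus sign in \eqref{energy} is essential to the mechanism. We make no claim about the system with two positive signs, whose $H^1$ norm is bounded.

\subsection{Beating along an infinite itinerary}
An \emph{itinerary} is a sequence $(q_j)_{j\in\Z}$ of integers in which any three consecutive terms are pairwise distinct. Set $K(t)=1/(1+e^{-2t})$.

\begin{theo}\label{thm1}
There exists $T_*$ such that the following holds for $T\geq T_*$ and $0<\eps\leq e^{-T}$. For every itinerary there are times $(t_j)_{j\in\Z}$, with $t_0=0$ and $|t_{j+1}-t_j-T|\leq1$, and a solution of \eqref{sys} with $\|u\|_{L^2}=\|v\|_{L^2}=1$, such that for all $j\in\Z$ and $|\eps^2t-t_j|\leq (T+1)/2$
\begin{align*}
|\wh u_{q_j}(t)|^2,\ |\wh v_{q_j}(t)|^2&=K(\eps^2t-t_j)+O(e^{-T/2}),\\
|\wh u_{q_{j-1}}(t)|^2,\ |\wh v_{q_{j-1}}(t)|^2&=1-K(\eps^2t-t_j)+O(e^{-T/2}),\\
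\sum_{n\neq q_{j-1},q_j}|\wh U_n(t)|&=O(e^{-T/2}).
\end{align*}
The implicit constants are absolute.
\end{theo}

The intervals in the statement cover $\R$, and the time needed for a transfer does not depend on the distance between the modes. The two components move together, which is why \eqref{energy} is not an obstacle. In particular, the restriction to opposite modes $q=-p$ which appears in \cite{GPT} for the system \eqref{sys} is not needed.

Chaotic-like exchanges between modes were obtained for several Hamiltonian equations on $\mathbb T^2$ by Giuliani, Guardia, Martin and Pasquali \cite{GGMP}, on finite time intervals. Since Theorem \ref{thm1} holds for all times, it gives chaos in the usual sense.

\begin{coro}\label{cor}
For every $\eps>0$, the flow of \eqref{sys} has compact invariant sets of arbitrarily large topological entropy, made of analytic functions with $\|u\|_{L^2}=\|v\|_{L^2}=1$.
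\end{coro}

\subsection{Growth of Sobolev norms}
To a solution we attach the conserved quantity
\[
\Lambda=\eps^2\|u\|_{L^2}\|v\|_{L^2}.
\]

\begin{theo}\label{thm2}
Fix any $\eps>0$ and $m_1,m_2>0$, and consider the solutions of \eqref{sys} with $\|u\|_{L^2}^2=m_1$ and $\|v\|_{L^2}^2=m_2$.
\begin{enumerate}[(i)]
\item For every $s>0$ there is $C>0$ such that all $H^s$ solutions satisfy
\[
\|U(t)\|_{H^s}\leq Ce^{\Lambda|t|}\|U(0)\|_{H^s},\qquad t\in\R .
\]
\item For every $s>0$ and $0<\gamma<1$ there are an $H^s$ solution and $C>0$ such that
\[
\|U(t)\|_{H^s}\geq C^{-1}e^{\gamma\Lambda|t|},\qquad t\in\R .
\]
\item Let $f:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\log f(t)=o(t)$. There is a $\mathcal C^\infty$ solution such that $\|U(t)\|_{H^s}/f(|t|)\to\infty$ as $|t|\to\infty$, for every $s>0$.
\item Assume $m_1=m_2$ and let $\nu\geq1$. There is a solution which belongs at each time to the Gevrey class of order $\nu$ (it is analytic if $\nu=1$), which satisfies $\|U(t)\|_{H^s}\asymp\la t\ra^{\nu s}$ for every $s>0$, and which tends weakly to $0$ in $L^2$ as $|t|\to\infty$.
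\end{enumerate}
\end{theo}

By (i) and (ii), the supremum of the growth exponents of $H^s$ solutions is exactly $\Lambda$, whatever $s>0$. Statement (iii) is optimal as well: applying (i) in $H^{ks}$ and interpolating with $L^2$ shows that a smooth solution is $O(e^{\Lambda|t|/k})$ in $H^s$ for every $k\geq1$. In (iv), the entire mass escapes to infinite frequency.

The growth occurs for small data. Indeed, the proof of (ii) gives data which stay bounded in $H^s$ as $\eps\to0$, and $\eps U$ solves \eqref{sys} with coupling constant $1$.

\subsection{Plan of the paper}
Section \ref{S2} outlines the argument and puts the system in normal form. Section \ref{S3} studies a two-mode orbit of the resonant system and the linearized equation along it. In Section \ref{S4} we glue infinitely many such orbits, which proves Theorem \ref{thm1} and Corollary \ref{cor}. Theorem \ref{thm2} is proved in Section \ref{S5}.

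\section{The normal form}\label{S2}

\subsection{Principle of the proof}
Cross-phase modulation is known to destabilize plane waves \cite{Agr}. For \eqref{sys}, a perturbation of a constant state with wave number $k$ has frequencies $\pm(k^4\pm2ik^2\Lambda)^{1/2}$. Thus \emph{every} mode $k\neq0$ is hyperbolic, with an exponent close to $\Lambda$. No elliptic direction remains in which errors could accumulate, and this is what gives access to infinite times.

As in \cite{CKSTT}, the resonant system has orbits which connect plane waves. They are not transverse: each of them has a free time and a free phase. We first solve the equation up to two real conditions per transfer, and then recognize these conditions as the criticality of an action. This scheme comes from the theory of multibump orbits; see S\'er\'e \cite{Sere} and, for the version closest to ours, Berti and Bolle \cite{BB}.

Two consecutive transfers involve different modes, so their usual linear interaction vanishes. What remains is a term of size $Te^{-2T}$, due to a resonance at the saddle of the kind met in \cite{GK}. This term is convex in the length $T$ of the gap. We can therefore minimize the action, comparing its values as in Aubry--Mather theory, without any information on its dependence on the phases.

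The construction takes place in the Wiener algebra, where no estimate sees the size of the modes. Regularity is recovered at the end.

\subsection{Hamiltonian formulation and Birkhoff normal form}
Write $z_n=(\alpha_n,\beta_n)=(\wh u_n,\wh v_n)$. The phase space is $\F=\ell^1(\Z;\C^2)$, with norm $\|z\|=\sum|z_n|$. We set
\begin{gather*}
(\alpha|\alpha')=\sum\alpha_n\ov{\alpha_n'},\qquad \la z,z'\ra=\Re(\alpha|\alpha')+\Re(\beta|\beta'),\qquad \J(\alpha,\beta)=(i\alpha,-i\beta),\\
I=(\alpha|\alpha),\qquad J=(\beta|\beta),\qquad S_n=\alpha_n\ov\beta_n,\qquad S=\sum S_n .
\end{gather*}
Gradients are taken with respect to $\la\cdot,\cdot\ra$. When several vectors are present, we write $z=(\alpha^z,\beta^z)$. The \emph{gauge} group $\mathbb T^2$ acts by multiplying $\alpha$ and $\beta$ by two constant phases. A \emph{plane wave} is a vector supported by a single mode. A weight $w:\Z\to[1,\infty)$ is \emph{admissible} if
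\[
w(n_1-n_2+n_3)\leq w(n_1)w(n_2)w(n_3),
\]
and we then put $\|z\|_w=\sum w(n)|z_n|$.

The system \eqref{sys} reads $\J\dot z=\nabla H$, with $H=N+\eps^2P$ and
\[
N=\frac12\sum n^2(|\alpha_n|^2-|\beta_n|^2),\qquad P=\frac12\sum_{n_1-n_2+n_3-n_4=0}\alpha_{n_1}\ov\alpha_{n_2}\beta_{n_3}\ov\beta_{n_4}.
\]
The flow of $N$ is $E_tz=(e^{-in^2t}z_n)_n$. It multiplies a monomial of $P$ by $e^{-i\Omega t}$, where
\begin{equation}\label{Omega}
\Omega=n_1^2-n_2^2+n_3^2-n_4^2=2(n_1-n_2)(n_1-n_4).
\end{equation}
The terms with $\Omega=0$ therefore add up to $P^{res}=\frac12IJ+Z$, where
\[
Z=\frac12\Big(|S|^2-\sum|S_n|^2\Big)=\sum_{m<n}\Re(S_m\ov S_n).
\]

\begin{prop}\label{NF}
Let $\rho>0$. For $\eps$ small enough there are a symplectic map $\tau$ and a real function $R$, defined for $\|z\|\leq\rho$, such that $H\circ\tau=N+\eps^2P^{res}+\eps^4R$ and:
\begin{enumerate}[(i)]
\item $\tau$ preserves $I$ and $J$, and $R$ is gauge invariant.
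\item $\nabla R$ is smooth with values in $\F$, and it is bounded uniformly in $\eps$, as is each of its derivatives. Both $R$ and $\nabla R$ vanish at plane waves.
\item If $w$ is admissible and $\|z\|_w\leq\rho$, then $\|\tau(z)-z\|_w\leq C_\rho\eps^2$ and $\|\nabla R(z)\|_w\leq C_\rho$, where $C_\rho$ does not depend on $w$.
\end{enumerate}
\end{prop}

\begin{proof}
This is the usual Birkhoff step, as in \cite{GV,GPT}. Put $X_F=\J^{-1}\nabla F$, $\{F,F'\}=dF\cdot X_{F'}$ and $P^{nr}=P-P^{res}$. Multiplying each monomial of $P^{nr}$ by $i/\Omega$, we get a real Hamiltonian $\Xi$ with $\{\Xi,N\}=P^{nr}$. Since $|\Omega|\geq1$, the cubic vector fields of $\Xi$, $P^{res}$ and $P^{nr}$ are bounded for each norm $\|\cdot\|_w$, with absolute constants. Let $\tau^\sigma$ be the flow of $\eps^2\Xi$ and $\tau=\tau^1$. Differentiating $(N+\eps^2P^{res}+\sigma\eps^2P^{nr})\circ\tau^\sigma$ in $\sigma$ gives the identity, with
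\[
R=\int_0^1\{P^{res}+\sigma P^{nr},\Xi\}\circ\tau^\sigma\,d\sigma .
\]
The unboundedness of $N$ is harmless: after conjugation by $E_t$, it only enters through $\partial_t(\Xi\circ E_t)=P^{nr}\circ E_t$, whose vector field is bounded. The estimates follow from $X_{F\circ\tau^\sigma}=(D\tau^\sigma)^{-1}X_F\circ\tau^\sigma$, and (i) from the gauge invariance of all the monomials.

The field $X_\Xi$ vanishes at plane waves, hence so does $R$. Moreover $R$ is invariant under the maps $z_n\mapsto e^{i(n-p)x}z_n$, which fix the plane waves of mode $p$. At such a point $\nabla R$ is thus supported by the mode $p$, along which $R=0$. Hence $\nabla R=0$ there.
\end{proof}

Set $R_t=R\circ E_{t/\eps^2}$, which is $2\pi\eps^2$-periodic in $t$. Suppose that $z$ stays in the ball and solves
\begin{equation}\label{slow}
\J\dot z=\nabla Z(z)+\eps^2\nabla R_t(z)+(f_1(t)\alpha,f_2(t)\beta)
\end{equation}
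for some real continuous functions $f_1,f_2$. The last term only produces a gauge rotation, and so does the Hamiltonian $\frac12IJ$. Hence, for a suitable $g(t)\in\mathbb T^2$,
\begin{equation}\label{back}
\wh U(t)=\tau\big(g(t)E_tz(\eps^2t)\big)
\end{equation}
defines a solution of \eqref{sys}. It is continuous in $(t,x)$, so it lies in the uniqueness class $L^4_{loc}$ of \cite{Bou93}.

\section{The reduced model}\label{S3}
We fix $\mu>0$ and work with the masses $I=\mu$ and $J=1/\mu$. Constants may depend on $\mu$, but never on the modes.

\subsection{A connecting orbit}
The resonant system $\J\dot z=\nabla Z$ is
\begin{equation}\label{res}
i\dot\alpha_n=(S-S_n)\beta_n,\qquad -i\dot\beta_n=\ov{(S-S_n)}\,\alpha_n .
\end{equation}
Let $p\neq q$ and $\theta\in\R/2\pi\Z$. The curve with $z_p=(a,b)$, $z_q=e^{i\theta}c\,(1,i)$ and no other mode, where $a,b,c$ are real, solves \eqref{res} if
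\[
\dot a=-c^2b,\qquad \dot b=-c^2a,\qquad \dot c=abc .
\]
We want $a^2+c^2=\mu$ and $b^2+c^2=1/\mu$. Put $m=\min(\mu,1/\mu)$ and solve
\begin{equation}\label{angle}
\dot\vartheta=\sin\vartheta\sqrt{1-m^2\sin^2\vartheta},\qquad\vartheta(0)=\pi/4 .
\end{equation}
If $\mu\geq1$ we take $c=\sqrt m\sin\vartheta$, $b=\sqrt m\cos\vartheta$ and $a=(1/m-c^2)^{1/2}$. If $\mu<1$ we exchange the formulas for $a$ and $b$. Denote the resulting solution by $h^{p,q,\theta}$. Since $\dot\vartheta\leq1$, the functions $a,b,c$ are positive on $[-\frac12,\frac12]$, and so is $(c/a)'=\mu bc/a^2$.

When $\mu=1$ we have $\tan\vartheta=e^t$ and $c^2=K$, and the whole mass goes from $p$ to $q$. When $\mu\neq1$, $\vartheta$ increases from $0$ to $\pi$, and the mass comes back to $p$. In both cases $h=h^{p,q,\theta}$ tends as $t\to\pm\infty$ to plane waves $e^\pm$. We have $S(e^-)=1$, while $S(e^+)=-i$ if $\mu=1$ and $S(e^+)=-1$ otherwise. For $\pm t\geq0$ we call \emph{main} the mode which carries $e^\pm$, and \emph{secondary} the other element of $\{p,q\}$.

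\begin{lemm}\label{tails}
For $\pm t\geq0$, the difference $h-e^\pm$ is $O(e^{-2|t|})$ on the main mode and $O(e^{-|t|})$ on the secondary mode. On the latter,
\[
S_n(h)=\pm ik_\pm(t)S(e^\pm),\qquad k_\pm(t)=\kappa_\pm e^{-2|t|}\big(1+O(e^{-2|t|})\big),
\]
where $k_\pm$ is real and $\kappa_\pm>0$.
\end{lemm}

\begin{proof}
The right-hand side of \eqref{angle}, which is $\sin\vartheta\cos\vartheta$ if $m=1$, is odd about each endpoint of the orbit. Its derivative is $1$ at the first endpoint and $-1$ at the second. So the distance from $\vartheta$ to its limit is a positive multiple of $e^{-|t|}(1+O(e^{-2|t|}))$. Since $S_p=ab$ and $S_q=-ic^2$, the claim holds with $k_-=c^2$, and with $k_+=a^2$ if $\mu=1$, $k_+=c^2$ otherwise.
\end{proof}

A \emph{transfer} is a curve $h(t)=g\,h^{p,q,\theta}(t-t_*)$, with $g\in\mathbb T^2$ and $t_*\in\R$. Its \emph{internal} modes are $p,q$, and the others are \emph{external}.

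\subsection{The linearized equation}
We use the following facts from \cite{Cop} and \cite[Lemma 4.2]{Pal}. Let $A(t)$ be a continuous matrix function. Assume that it has limits at $\pm\infty$ with no eigenvalue in the strip $|\Re\lambda|<1$, and with the same number of unstable eigenvalues.
\begin{itemize}
\item The system $\dot y=Ay$ has exponential dichotomies on both half-lines, with any exponent less than $1$. In particular, a solution on a half-line which is $O(e^{\sigma|t|})$ for some $\sigma<1$ decays exponentially.
\item If there is no nonzero bounded solution on $\R$, these dichotomies hold on $\R$.
\item For $|\sigma|<1$, the operator $\partial_t-A-\sigma$ is Fredholm of index $0$ from $\mathcal C^1_b$ to $\mathcal C^0_b$.
\end{itemize}

For a curve $\zeta$ in $\F$ and a function $y=(y_1,y_2)$ with values in $\C^2$, put
\[
L^{ext}_\zeta y=\J\dot y-\big(S(\zeta)y_2,\ov{S(\zeta)}y_1\big).
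\]
Along a transfer $h$, this is the linearization of \eqref{res} on each external mode.

\begin{lemm}\label{ext}
For every $0<\gamma'<1$, the operator $L_h^{ext}$ has a Green function bounded by $C_{\gamma'}e^{-\gamma'|t-t'|}$, and it has no nonzero null solution which is $O(e^{\gamma'|t|})$.
\end{lemm}

\begin{proof}
We may take $g=1$ and $t_*=0$. Since $|S(e^\pm)|=1$, the limit systems have the eigenvalues $1,1,-1,-1$ over $\R$. If $L_h^{ext}y=0$, then $\frac d{dt}(y_1\ov y_2)=-iS(h)|y|^2$. As $S(h)=ab-ic^2$, we get
\[
\frac d{dt}\Re(y_1\ov y_2)=-c^2|y|^2 .
\]
A solution which is $O(e^{\gamma'|t|})$ decays at both ends, so it vanishes by integration.
\end{proof}

The internal block is degenerate for two reasons: the gauge invariance, and the parameters $(t_*,\theta)$. We remove these degeneracies with two auxiliary terms, which will have no effect in the end. The first is the Hamiltonian
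\[
G(z,\zeta)=\big(\mu^{-1}I(z)-1\big)\Im(\alpha^z|\alpha^\zeta)+\big(\mu J(z)-1\big)\Im(\beta^z|\beta^\zeta).
\]
The differential of $z\mapsto\nabla Z(z)+\nabla_zG(z,\zeta)$ at $z=\zeta$ is the symmetric operator
\begin{equation}\label{B}
\B(\zeta)r=D\nabla Z(\zeta)r+2i\Big(\mu^{-1}(\alpha^\zeta|\alpha^r)\alpha^\zeta,\ \mu(\beta^\zeta|\beta^r)\beta^\zeta\Big).
\end{equation}
For the second, fix a nonzero $\psi\in\mathcal C_c^\infty(-\frac12,\frac12)$ with $\psi\geq0$. For a curve $z$ close to $h$, set
\begin{equation}\label{ell}
\ell(z)=\int\psi(t-t_*)\Big[e^{-i\theta}\frac{\alpha_q(t)}{\alpha_p(t)}-\frac ca(t-t_*)\Big]dt\in\C .
\end{equation}
This functional is invariant under time-dependent gauge rotations, and $\ell(h)=0$. Let $\lambda=d\ell(h)$, let $\lambda^*$ be its adjoint for $\int\la\cdot,\cdot\ra dt$, and put
\[
L_h=\J\partial_t-\B(h)+\lambda^*\lambda .
\]
A \emph{slow weight} is a function $\varpi:\R\to(0,\infty)$ whose logarithm is $\frac12$-Lipschitz. For $k=0,1$, let $X^k_\varpi$ be the space of curves $r\in\mathcal C^k(\R,\F)$ with finite norm $\sup_t\varpi(t)\sum_{l\leq k}\|r^{(l)}(t)\|$.

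\begin{lemm}\label{model}
For every transfer and every slow weight, $L_h:X^1_\varpi\to X^0_\varpi$ is invertible, and the norm of its inverse is bounded by a constant depending only on $\mu$.
\end{lemm}

\begin{proof}
By symmetry we take $g=1$ and $\theta=t_*=0$. The operator is block diagonal, and it acts by $L_h^{ext}$ on each external mode. Lemma \ref{ext} with $\gamma'=3/4$ deals with these modes. There remains the internal block, of real dimension $8$. Write $L^0=\J\partial_t-\B(h)$ and $h=(\alpha,\beta)$. The function $Z$ vanishes on plane waves, so by \eqref{B} the limit systems have the eigenvalues $2,2,-2,-2$ on the main mode. On the secondary mode they have the eigenvalues $1,1,-1,-1$.

$\bullet$ \emph{The kernel of $L^0$.} For real functions $g_1,g_2$, gauge invariance and \eqref{B} give
\begin{equation}\label{pure}
L^0(ig_1\alpha,ig_2\beta)=\big(-(\dot g_1+2g_1)\alpha,\ (\dot g_2-2g_2)\beta\big).
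\end{equation}
Let $r$ be a bounded solution of $L^0r=0$. As \eqref{res} preserves the masses, \eqref{B} shows that $\Re(\alpha^r|\alpha)$ and $\Re(\beta^r|\beta)$ are multiples of $e^{2t}$ and $e^{-2t}$. They therefore vanish, and
\[
r=(ig_1\alpha,ig_2\beta)+(y_1\alpha^\perp,y_2\beta^\perp),\qquad g_1,g_2\in\R,\quad y\in\C^2 .
\]
Here $\alpha^\perp=(-c,a)$ and $\beta^\perp=(-c,ib)$, with coordinates listed in the order $(p,q)$; these vectors are orthogonal to $\alpha$ and $\beta$. By \eqref{pure}, the projection of the equation on $\alpha^\perp,\beta^\perp$ is a closed system for $y$. Its limit at $-\infty$ has the eigenvalues $1,1,-1,-1$, so its bounded solutions form a space of real dimension at most $2$. If $y=0$, then $g_1=g_2=0$ by \eqref{pure}. Thus $\dim\ker L^0\leq2$.

We have $L^0\dot h=0$, because $(\alpha|\dot\alpha)=(\beta|\dot\beta)=0$. Next $L^0\partial_\theta h=-2c^2(\mu^{-1}\alpha,\mu\beta)$, so by \eqref{pure} we can add to $\partial_\theta h$ a bounded term $(ig_1\alpha,ig_2\beta)$ and obtain $k\in\ker L^0$. Finally
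\begin{equation}\label{nondeg}
\lambda\dot h=\int\psi\,(c/a)'>0,\qquad -i\lambda k=\int\psi\,c/a>0 .
\end{equation}
Hence $\lambda$ is an isomorphism from $\ker L^0$ onto $\C$.

$\bullet$ \emph{Inversion.} Let $L_hr=0$ with $r=O(e^{3|t|/4})$. Since $L^0r=0$ for $|t|\geq\frac12$, the function $r$ decays exponentially. Pairing the equation with any $k'\in\ker L^0$ and using the symmetry of $L^0$, we find $\Re(\lambda r\,\ov{\lambda k'})=0$. So $\lambda r=0$, then $r\in\ker L^0$, and finally $r=0$.

The operator $\lambda^*\lambda$ has finite rank. Consequently $L_h$ has index $0$, and is thus invertible, for each of the two weights $e^{\pm3t/4}$. By the uniqueness just proved, the two inverses agree on compactly supported functions. If $f$ is supported in $[l-1,l+1]$, the solution of $L_hr=f$ therefore satisfies $|r(t)|+|\dot r(t)|\leq Ce^{-3|t-l|/4}\sup|f|$. A partition of unity concludes the proof.
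\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{S4}
Fix $\mu>0$, $0<\gamma<1$ and an itinerary $(q_j)$. If $\mu=1$ we set $p_j=q_j$. If $\mu\neq1$ we assume that no $q_j$ is zero, and we set $p_j=0$. Throughout the section, $T$ is large in terms of $\mu$ and $\gamma$, we have $0<\eps\leq e^{-T}$, and constants depend only on $\mu$ and $\gamma$.

\subsection{Chains of transfers}
A \emph{chain} is a family $\Gamma=(t_j,\theta_j)$, indexed by $j\in\Z$ or by $|j|\leq M$, whose gaps $T_j=t_{j+1}-t_j$ lie in $[T-1,T+1]$. It defines transfers
\[
h_j(t)=g_j\,h^{p_{j-1},q_j,\theta_j}(t-t_j),
\]
where the $g_j\in\mathbb T^2$ are determined by $g_0=1$ and by $h_j(+\infty)=h_{j+1}(-\infty)$. We call this common plane wave $e_j$; it is carried by $p_j$. The $g_j$ do not depend on the times. Let $\ell_j$ and $\lambda_j$ be the functionals attached to $h_j$, and let $d(t)=\min_j|t-t_j|$.

Choose a smooth function $0\leq\phi\leq1$, equal to $1$ on $[3-T,T-3]$ and supported in $[2-T,T-2]$, with $|\dot\phi|\leq2$. On $[t_j,t_{j+1}]$ define
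\[
\zeta=e_j+\phi(t-t_j)(h_j-e_j)+\phi(t-t_{j+1})(h_{j+1}-e_j).
\]
For a finite chain, put $\zeta=h_{\pm M}$ on the two remaining half-lines. Then $\zeta=h_j$ for $|t-t_j|\leq1$, and $\zeta(t)$ is always within $Ce^{-d(t)}$ of a plane wave.

\begin{lemm}\label{approx}
The error $\mathcal E=\J\dot\zeta-\nabla Z(\zeta)$ satisfies
\begin{equation}\label{resid}
\|\mathcal E(t)\|+|I(\zeta)-\mu|+|J(\zeta)-\mu^{-1}|\leq Ce^{-T-d(t)} .
\end{equation}
Moreover $\la\J\dot\zeta,\zeta\ra=0$ and, with $\kappa=\kappa_+\kappa_-$,
\begin{equation}\label{inter}
-\int_{t_j}^{t_{j+1}}Z(\zeta)\,dt=\kappa Te^{-2T_j}+O(e^{-2T}).
\end{equation}
On the two end half-lines of a finite chain, $Z(\zeta)=0$.
\end{lemm}

\begin{proof}
On the end half-lines $\zeta$ is an exact transfer. On $[t_j,t_{j+1}]$, put $x=h_j-e_j$, $y=h_{j+1}-e_j$, $\xi=e^{t_j-t}$ and $\eta=e^{t-t_{j+1}}$. Then $\xi\eta\leq Ce^{-T}$ and $\xi+\eta\leq2e^{-d}$. By our assumptions on the itinerary, the mode $p_j$ and the secondary modes of $x$ and $y$ are three distinct modes.

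Where both cutoffs equal $1$, we have
\[
\mathcal E=\nabla Z(e_j+x)+\nabla Z(e_j+y)-\nabla Z(e_j+x+y),\qquad \nabla Z(e_j)=0 ,
\]
so each term of $\mathcal E$ contains both $x$ and $y$. No monomial of $\nabla Z$ involves three distinct modes. By Lemma \ref{tails} there is thus no term of size $\xi\eta$, and $\mathcal E=O(\xi^2\eta+\xi\eta^2)$. The mass defects are $2\Re(\alpha^x|\alpha^y)$ and $2\Re(\beta^x|\beta^y)$, which are $O(\xi^2\eta^2)$. Where a cutoff differs from $1$, we have $d\leq4$, and $\zeta$ is $O(e^{-T})$-close in $\mathcal C^1$ to an exact transfer. This proves \eqref{resid}.

On $[t_j,t_{j+1}]$ each coordinate of $\zeta$ stays on a fixed real line of $\C$. Hence $\la\J\dot\zeta,\zeta\ra=0$, and $S_{p_j}(\zeta)$ is a real multiple of $S(e_j)$. By Lemma \ref{tails}, only the pair of secondary modes contributes to $Z$:
\[
Z(\zeta)=-(\phi^2k_+)(t-t_j)\,(\phi^2k_-)(t-t_{j+1}).
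\]
Integration gives \eqref{inter}.
\end{proof}

\subsection{The modified equation}
For $z=\zeta+r$, set
\begin{equation}\label{mod}
\G_\Gamma(r)=\J\dot z-\nabla Z(z)-\eps^2\nabla R_t(z)-\nabla_zG(z,\zeta)+\sum_jd\ell_j(z)^*\ell_j(z),
\end{equation}
and let $L_\Gamma=\J\partial_t-\B(\zeta)+\sum_j\lambda_j^*\lambda_j$.

\begin{lemm}\label{glue}
For every slow weight, $L_\Gamma:X_\varpi^1\to X^0_\varpi$ is invertible and $\|L_\Gamma^{-1}\|\leq C$. Moreover, let $\omega(t,n)\geq1$ be bounded, with $\log\omega(\cdot,n)$ $\gamma$-Lipschitz for each $n$. Then for all $y\in\mathcal C^1_b(\R,\F)$
\begin{equation}\label{apriori}
\sup_t\sum_n\omega(t,n)|y_n(t)|\leq C\sup_t\sum_n\omega(t,n)|L_\zeta^{ext}y_n(t)| .
\end{equation}
\end{lemm}

\begin{proof}
Take smooth functions $\chi_j$ with $\sum\chi_j^2=1$ and $|\dot\chi_j|\leq C/T$, where $\chi_j$ equals $1$ for $|t-t_j|\leq1$ and is supported in $|t-t_j|\leq2T/3$. For a finite chain, the two extreme functions are continued by $1$ on the end half-lines. On the support of $\chi_j$ we have $\|\zeta-h_j\|\leq Ce^{-T/3}$. Therefore $L_\Gamma\chi_j-\chi_jL_{h_j}$ and $\chi_jL_\Gamma-L_{h_j}\chi_j$ act pointwise in time, have norm $O(1/T)$, and vanish outside this support.

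Let $Q=\sum\chi_jL_{h_j}^{-1}\chi_j$. At most two terms are nonzero at each time, so Lemma \ref{model} shows that $Q$ is bounded and that both $L_\Gamma Q$ and $QL_\Gamma$ equal $\mathrm{Id}+O(1/T)$. This proves the first claim.

By Lemma \ref{ext} with $\gamma'=(1+\gamma)/2$, the operators $(L^{ext}_{h_j})^{-1}$, acting mode by mode, are bounded for the norm in \eqref{apriori}. The same construction applies, since all the error terms now act mode by mode too.
\end{proof}

\begin{lemm}\label{solve}
The equation $\G_\Gamma(r)=0$ has a solution $r_\Gamma$ such that
\begin{equation}\label{rsize}
\|r_\Gamma(t)\|+\|\dot r_\Gamma(t)\|\leq Ce^{-T-d(t)/2}.
\end{equation}
For two chains, the difference $y=r_\Gamma-r_{\Gamma'}$ satisfies
\begin{equation}\label{local}
\|y(t)\|+\|\dot y(t)\|\leq C\sup_{t'}e^{-|t-t'|/2}\|\G_\Gamma(r_{\Gamma'})(t')\|,
\end{equation}
and $\|\G_\Gamma(r_{\Gamma'})(t')\|\leq Ce^{-T}$ for all $t'$. The curve $z_\Gamma=\zeta+r_\Gamma$ has masses $I=\mu$ and $J=1/\mu$. If all the $\ell_j(z_\Gamma)$ vanish, it solves \eqref{slow} with $f_1,f_2=O(e^{-T})$.
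\end{lemm}

\begin{proof}
Write $\G_\Gamma(r)=\G_\Gamma(0)+L_\Gamma r+\mathcal N(r)$. The nonlocal terms only involve time intervals of length $1$. Hence, for every slow weight and for $r,r'$ uniformly small,
\[
\|\mathcal N(r)-\mathcal N(r')\|_{X^0_\varpi}\leq C\big(\eps^2+\sup\|r\|+\sup\|r'\|\big)\|r-r'\|_{X^0_\varpi}.
\]
By \eqref{resid}, and because $\nabla R$ vanishes at plane waves, $\|\G_\Gamma(0)(t)\|\leq Ce^{-T-d(t)}$. The contraction principle with $\varpi=e^{d/2}$ gives $r_\Gamma$ and \eqref{rsize}, and the bound on $\G_\Gamma(r_{\Gamma'})$ follows. The same Lipschitz estimate with $\varpi(t')=e^{-|t-t'|/2}$ gives \eqref{local}.

Since $Z$, $R_t$ and the $\ell_j$ are gauge invariant, only $G$ can change the masses. We find, for $z=z_\Gamma$,
\[
\dot I=2\mu^{-1}\Re(\alpha^\zeta|\alpha^z)\,(I-\mu),\qquad \dot J=-2\mu\Re(\beta^\zeta|\beta^z)\,(J-\mu^{-1}).
\]
The two coefficients are close to $2$ and $-2$, while $I$ and $J$ are bounded on $\R$. This forces $I=\mu$ and $J=1/\mu$. Then $\nabla_zG=(f_1\alpha^z,f_2\beta^z)$, with $f_1=2\mu^{-1}\Im(\alpha^r|\alpha^\zeta)$ and $f_2=2\mu\Im(\beta^r|\beta^\zeta)$.
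\end{proof}

By uniqueness in the contraction principle, translating all the $t_j$ by a multiple of $2\pi\eps^2$ simply translates $r_\Gamma$.

\subsection{Choice of the times and of the phases}
For a finite chain, define the action
\[
W(\Gamma)=\int_\R\Big[\frac12\la\J\dot z,z\ra-Z(z)-\eps^2R_t(z)\Big]dt+\frac12\sum_j|\ell_j(z)|^2,\qquad z=z_\Gamma .
\]
The weight $e^{d/2}$ is now equivalent to $\varpi=e^{|t|/2}$. By the implicit function theorem, $r_\Gamma\in X^1_\varpi$ is a $\mathcal C^1$ function of $\Gamma$, and therefore so is $W$.

\begin{lemm}\label{crit}
If $\partial_{t_j}W=\partial_{\theta_j}W=0$, then $\ell_j(z_\Gamma)=0$.
\end{lemm}

\begin{proof}
Let $\partial$ be one of these two derivatives. By \eqref{mod}, the variation of the curve contributes to $\partial W$ the amount
\[
\int\la(f_1\alpha^z,f_2\beta^z),\partial z\ra\,dt+\frac12\Big[\la\J\partial z,z\ra\Big]_{-\infty}^{+\infty}.
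\]
The integral vanishes because the masses do not depend on $\Gamma$. If $\mu\neq1$, the limits $z(\pm\infty)$ do not depend on $\Gamma$. If $\mu=1$, they depend on it only through a phase common to both components, and $\la\J iz,z\ra=J-I=0$. So the boundary term vanishes as well.

There remains the explicit dependence of \eqref{ell} on the parameters. It gives $\partial W=\Re(\ov{\ell_j}\,\partial\ell_j)$, where $\partial\ell_j$ is computed at fixed $z$. Now
\[
\partial_{t_j}\ell_j=\int\psi\,(c/a)'+O(e^{-T}),\qquad \partial_{\theta_j}\ell_j=-i\int\psi\,c/a+O(e^{-T}),
\]
and by \eqref{nondeg} these two numbers form a real basis of $\C$.
\end{proof}

The next estimate is the key point. Its error term does not depend on the length of the chain.

\begin{lemm}\label{shift}
Let $\Gamma,\Gamma'$ be finite chains and $-M\leq j<M$. Assume that $\Gamma'$ is obtained from $\Gamma$ by adding $\sigma\in2\pi\eps^2\Z$ to all the $t_l$ with $l>j$. Then
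\[
W(\Gamma')-W(\Gamma)=\kappa T\big(e^{-2(T_j+\sigma)}-e^{-2T_j}\big)+O(e^{-2T}).
\]
\end{lemm}

\begin{proof}
Since $\la\J\dot\zeta,\zeta\ra=0$, an integration by parts gives
\begin{equation}\label{split}
W=-\int Z(\zeta)\,dt+\int D\,dt+\frac12\sum_l|\ell_l|^2,
\end{equation}
where
\[
D=\la\mathcal E,r\ra+\tfrac12\la\J\dot r,r\ra-\big[Z(\zeta+r)-Z(\zeta)-\la\nabla Z(\zeta),r\ra\big]-\eps^2R_t(\zeta+r).
\]
In the first term of \eqref{split} only the $j$-th gap changes, and \eqref{inter} yields the announced main term. We split the rest into three parts.

$\bullet$ By \eqref{resid}, \eqref{rsize} and the vanishing of $R$ to second order at plane waves, $|D|\leq Ce^{-2T-d}$. So the integral of $D$ over the $j$-th gap is $O(e^{-2T})$ for both chains.

$\bullet$ For $t\leq t_j+1$ the two curves $\zeta$ coincide, and so do the two equations. Thus $\G_\Gamma(r_{\Gamma'})$ vanishes there. By \eqref{local}, $r_\Gamma-r_{\Gamma'}$ and its derivative are $O(e^{-T-(t_j-t)/2})$ on this half-line. On vectors of size $O(e^{-T})$, the density $D$ is Lipschitz in $(r,\dot r)$ with constant $O(e^{-T})$, and the same is true of each $|\ell_l|^2$. Hence the values of $\int_{-\infty}^{t_j}D+\frac12\sum_{l\leq j}|\ell_l|^2$ for the two chains differ by $O(e^{-2T})$.

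$\bullet$ Translating the whole of $\Gamma'$ by $-\sigma$ does not change its action. The previous argument then applies to $t\geq t_{j+1}$ and $l>j$.
\end{proof}

\begin{prop}\label{exist}
There is a chain indexed by $\Z$ such that $\ell_j(z_\Gamma)=0$ for all $j$.
\end{prop}

\begin{proof}
The chains indexed by $|j|\leq M$ form a compact set modulo translations by $2\pi\eps^2\Z$. Let $\Gamma^M$, with $t_0\in[0,2\pi\eps^2]$, minimize
\[
\widetilde W=W+2\kappa Te^{-2T}(t_M-t_{-M}).
\]
Suppose that one of its gaps is $T_j=T\pm1$. Choose $\sigma\in2\pi\eps^2\Z$ with $|\sigma\pm1|\leq2\pi\eps^2$. By Lemma \ref{shift}, the corresponding shift changes $\widetilde W$ by
\[
\kappa Te^{-2T}\big(1-e^{\mp2}\mp2\big)+O(e^{-2T}).
\]
For large $T$ this is negative with both signs, a contradiction. So the minimum is interior, and Lemma \ref{crit} gives $\ell_j(z_{\Gamma^M})=0$ for $|j|<M$.

Along a subsequence, all the times and phases of $\Gamma^M$ converge to those of an infinite chain $\Gamma$. Then $\G_{\Gamma^M}(r_\Gamma)$ is bounded and tends locally uniformly to $\G_\Gamma(r_\Gamma)=0$. By \eqref{local}, $r_{\Gamma^M}\to r_\Gamma$ locally uniformly in $\F$, and the equalities $\ell_j=0$ pass to the limit.
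\end{proof}

\subsection{Regularity and conclusion}

\begin{prop}\label{main}
There are an infinite chain with $t_0=0$ and a solution $U$ of \eqref{sys} with masses $\mu$ and $1/\mu$ such that, for all $t\in\R$,
\begin{equation}\label{close}
\sum_n\Big(\big||\wh u_n(t/\eps^2)|-|\alpha_n^\zeta(t)|\big|+\big||\wh v_n(t/\eps^2)|-|\beta_n^\zeta(t)|\big|\Big)\leq Ce^{-T}.
\end{equation}
Moreover, let $\omega(t,n)$ be any weight such that
\begin{enumerate}[(a)]
\item $\omega(t,\cdot)$ is admissible for each $t$,
\item $\log\omega(\cdot,n)$ is $\gamma$-Lipschitz for each $n$,
\item $\omega(t,p_j)\leq3$ and $\omega(t,q_j)\leq3$ for $t\in[t_j,t_{j+1}]$.
\end{enumerate}
Then
\begin{equation}\label{weighted}
\sup_{t\in\R}\sum_n\omega(t,n)|\wh U_n(t/\eps^2)|\leq C .
\end{equation}
\end{prop}

\begin{proof}
Let $z=z_\Gamma$ be given by Proposition \ref{exist}. It solves \eqref{slow}, and we define $U$ by \eqref{back}. Then \eqref{close} follows from \eqref{rsize} and Proposition \ref{NF}. Since \eqref{sys} is autonomous, we can arrange $t_0=0$ by a final translation.

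For $A\geq1$, the bounded weight $\omega_A=\min(\omega,A)$ also satisfies (a)--(c). The function $Y(A)=\sup_t\|z(t)\|_{\omega_A(t)}$ is finite and continuous, and $Y(1)\leq C$. By \eqref{slow}, \eqref{res} and \eqref{rsize},
\[
|L_\zeta^{ext}z_n|\leq C|\zeta_n|+Ce^{-T}|z_n|+\eps^2|(\nabla R_t(z))_n| ,
\]
where we used $|z_n|^3\leq C|\zeta_n|+Ce^{-T}|z_n|$.

We claim that $\|\zeta(t)\|_{\omega(t)}\leq C$. On $[t_j,t_{j+1}]$, the main mode has weight at most $3$. By (b) and (c), the secondary modes have weights at most $3e^{\gamma(t-t_j)}$ and $3e^{\gamma(t_{j+1}-t)}$, while their sizes are $O(e^{t_j-t})$ and $O(e^{t-t_{j+1}})$. This proves the claim.

Therefore \eqref{apriori} gives, with a constant $C_0\geq Y(1)$ depending only on $\mu$ and $\gamma$,
\[
Y(A)\leq C_0\Big(1+e^{-T}Y(A)+\eps^2\sup_t\|\nabla R_t(z)\|_{\omega_A(t)}\Big).
\]
Apply Proposition \ref{NF}(iii) with $\rho=3C_0$. For large $T$, the bound $Y(A)\leq3C_0$ implies $Y(A)\leq2C_0$. By continuity, $Y(A)\leq2C_0$ for all $A$. We let $A\to\infty$ and use Proposition \ref{NF}(iii) once more to pass from $z$ to $U$.
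\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\mu=1$ and $\gamma=1/2$. For $|t-t_j|\leq(T+1)/2$ we have $\|\zeta-h_j\|\leq Ce^{-T/2}$. Since $c^2=K$ and $a^2=b^2=1-K$, the theorem follows from \eqref{close}.
\end{proof}

To remove the smallness of $\eps$ we shall use the following scaling. If $Q\geq1$ is an integer and $U$ solves \eqref{sys} with parameter $\eps/Q$, then
\begin{equation}\label{scaling}
(t,x)\mapsto U(Q^2t,Qx)
\end{equation}
solves \eqref{sys} with parameter $\eps$, and it has the same masses.

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{scaling} we may assume $\eps\leq e^{-T}$, with $T$ large and fixed. Let $k\geq4$. Let $\mathcal K$ be the set of data with unit masses whose solution satisfies \eqref{weighted} for $\omega=e^{|n|/k}$. It is invariant, compact in $\F$, and made of analytic functions. It contains the solutions attached to all the itineraries with values in $\{1,\dots,k\}$.

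Take two such itineraries with $q_{-1}=q'_{-1}$ and $q_0=q_0'$. Suppose that the two solutions stay $\delta$-close for $0\leq\eps^2t\leq(T+1)M$, where $\delta$ is a small absolute constant. We claim that $q_j=q'_j$ and $|t_j-t_j'|\leq1$ for $0\leq j\leq M$. If this holds at rank $j<M$, then $|t_{j+1}-t'_{j+1}|\leq3$. At time $t_{j+1}/\eps^2$, the first solution has about half of its mass on $q_{j+1}$, while the second is concentrated on $q_j$ and $q'_{j+1}$. So $q'_{j+1}=q_{j+1}$, and $K(t_{j+1}-t'_{j+1})$ is close to $1/2$. This proves the claim by induction.

We thus have $(k-2)^M$ orbits which are $\delta$-separated on this interval. The entropy on $\mathcal K$ is at least $\eps^2\log(k-2)/(T+1)$, and $k$ is arbitrary.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{S5}

\subsection{The upper bound}
Replacing $U$ by $\eps U$, we may take $\eps=1$. By time reversal and density, it is enough to consider smooth solutions and $t\geq0$. Let $X^{\sigma,b}$ be the Bourgain space with weight $\la n\ra^\sigma\la\xi+n^2\ra^b$, where $\xi$ is the time frequency. We use two standard facts from \cite{Bou93} (see also \cite{Tao}). The first is the embedding $X^{0,3/8}\subset L^4(\R\times\Sone)$. The second is the resulting local theory with persistence of regularity: given $0<b<1/2$, there are $\delta,C>0$, depending only on $b$, $s$ and the masses, such that
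\begin{equation}\label{lwp}
\|\mathbf 1_{[0,t]}U\|_{X^{\sigma,b}}\leq C\|U(0)\|_{H^\sigma},\qquad0\leq t\leq\delta,\quad0\leq\sigma\leq s .
\end{equation}

Put $w_n=\la n\ra^{2s}$ and $E=\sum w_n|z_n|^2$, where now $z=\wh U$. The equation gives, after symmetrization,
\[
\dot E=\Im\sum_{n_1-n_2+n_3-n_4=0}(w_{n_2}-w_{n_1}+w_{n_3}-w_{n_4})\,\alpha_{n_1}\ov\alpha_{n_2}\beta_{n_3}\ov\beta_{n_4}.
\]
The terms with $n_1=n_2$ vanish. Those with $n_1=n_4$ add up to
\[
4\Im\Big(S\sum w_n\ov S_n\Big)\leq2|S|E\leq2\Lambda E .
\]
In the other terms, \eqref{Omega} gives $|n_1-n_2|=|n_3-n_4|\leq|\Omega|$. Let $\eta=\min(s,1/10)$, and let $N_1\geq N_2$ be the two largest of the $\la n_l\ra$. They are comparable, so
\[
|w_{n_2}-w_{n_1}|+|w_{n_3}-w_{n_4}|\leq C(N_1N_2)^{s-\eta/2}|\Omega|^\eta .
\]
We integrate over $[0,t]$ and take Fourier transforms in time. The time frequencies satisfy $\xi_1-\xi_2+\xi_3-\xi_4=0$, hence $|\Omega|\leq\sum_l|\xi_l+n_l^2|$. By H\"older's inequality and the $L^4$ embedding, these terms contribute at most
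\[
C\|\mathbf 1_{[0,t]}U\|^2_{X^{s-\eta/2,b}}\|\mathbf 1_{[0,t]}U\|^2_{X^{0,b}},\qquad b=\tfrac38+\eta<\tfrac12 .
\]
By \eqref{lwp} and interpolation with the mass, this is at most $CE(0)^{1-\sigma}$, with $\sigma=\eta/(2s)$. Gronwall's lemma yields
\[
E(t)\leq e^{2\Lambda t}\big(E(0)+CE(0)^{1-\sigma}\big),\qquad0\leq t\leq\delta .
\]
The masses are conserved, so we can iterate. The sequence $y_k=e^{-2\Lambda k\delta}E(k\delta)$ satisfies
\[
1+y_{k+1}\leq\big(1+Ce^{-2\sigma\Lambda k\delta}\big)(1+y_k).
\]
The infinite product converges, so $y_k\leq C(1+E(0))$. As $E(0)\geq m_1+m_2$, this proves (i).

\subsection{The growing solutions}
Multiplying $U$ by a constant changes $\eps$ but not $\Lambda$. We may therefore assume that $m_1=\mu$, $m_2=1/\mu$ and $\Lambda=\eps^2$. We fix $\gamma\in(0,1)$ and a large $T$. By \eqref{scaling}, we may also assume that $\eps\leq e^{-T}$. Let $U$ be given by Proposition \ref{main}. We first record two facts which hold for every itinerary allowed there.

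By \eqref{close}, $|\wh u_{q_j}(t_j/\eps^2)|\geq c(0)/2$. Applying (i) between the times $t$ and $t_j/\eps^2$, we get for every $s>0$
\begin{equation}\label{lower}
\|U(t)\|_{H^s}\geq C^{-1}\la q_j\ra^s,\qquad\eps^2t\in[t_j,t_{j+1}],
\end{equation}
with $C$ independent of $j$. The second fact is the criterion
\begin{equation}\label{criterion}
\sup_j|q_j|^se^{-\gamma(T-1)|j|}<\infty\quad\Longrightarrow\quad U(0)\in H^s .
\end{equation}
To prove it, take
\[
\omega(t,n)=\Big(1+\frac{|n|}{Ae^{\gamma|t|/s}}\Big)^s .
\]
This weight satisfies (a) and (b). On $[t_j,t_{j+1}]$ we have $|t|\geq(T-1)(|j|-1)$, so (c) holds for large $A$. Then \eqref{weighted} bounds $\|U(0)\|_{H^s}$. For a fixed itinerary, the bound does not depend on $\eps$.

Given numbers $Q_j\geq1$, the formula $q_j=3\lceil Q_j\rceil+(j\bmod3)$ defines an itinerary with $Q_j\leq q_j\leq8Q_j$.

\smallskip
$\bullet$ \emph{Proof of (ii).} Take $Q_j=e^{\gamma(T-1)|j|/s}$. By \eqref{criterion}, $U$ is an $H^s$ solution. In \eqref{lower} we have $|j|+1\geq\Lambda|t|/(T+1)$, so
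\[
\|U(t)\|_{H^s}\geq C^{-1}\exp\Big(\gamma\,\frac{T-1}{T+1}\,\Lambda|t|\Big).
\]
The factor in front of $\Lambda|t|$ can be made arbitrarily close to $1$.

\smallskip
$\bullet$ \emph{Proof of (iii).} Put
\[
F_j=\log\Big(2+|j|+f\big(\eps^{-2}(T+1)(|j|+1)\big)\Big),\qquad Q_j=\exp\sqrt{|j|F_j}.
\]
Then $F_j\to\infty$ and $F_j=o(|j|)$. Hence $\log q_j=o(|j|)$, and $U$ is smooth by \eqref{criterion}. On the other hand $\log q_j/F_j\to\infty$, and $f(|t|)\leq e^{F_j}$ when $\eps^2t\in[t_j,t_{j+1}]$. We conclude with \eqref{lower}.

\smallskip
$\bullet$ \emph{Proof of (iv).} Here $\mu=1$. We take the increasing itinerary $q_j=\operatorname{sgn}(j)\lfloor|j|^\nu\rfloor$. Let $y(t)$ be the piecewise affine function with $y(t_j)=j$, and set
\[
\Phi(y,n)=\Big((1+|y|)^\nu+\big|n-\operatorname{sgn}(y)|y|^\nu\big|\Big)^{1/\nu}-(1+|y|),\qquad\omega(t,n)=e^{\Phi(y(t),n)/4}.
\]
The function $\Phi$ is an increasing concave function of $|n-\operatorname{sgn}(y)|y|^\nu|$ which vanishes at $0$. It is thus subadditive, and (a) holds. We have $|\partial_y\Phi|\leq3$ and $|\dot y|\leq1/(T-1)$, which gives (b). Since $\Phi(j,q_j)\leq1$, we get $\omega(t,q_j)\leq e$ on $[t_j,t_{j+1}]$, which is (c).

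So \eqref{weighted} holds. At each time it shows that $\wh U_n=O(e^{-|n|^{1/\nu}/4})$, which is the Gevrey regularity. Next,
\[
\la n\ra^s\leq(1+|y|+\Phi)^{\nu s}\leq C(1+|y|)^{\nu s}\,\omega .
\]
Hence $\|U(t)\|_{H^s}\leq C\la t\ra^{\nu s}$, and \eqref{lower} gives the reverse inequality. Finally, for fixed $n$ we have $\Phi(y,n)\sim(2^{1/\nu}-1)|y|$ as $|y|\to\infty$. By \eqref{weighted}, every Fourier coefficient of $U(t)$ tends to $0$, so $U(t)\rightharpoonup0$ in $L^2$. \qed

\end{document}
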